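# Logarithmic corrections to the scaling of tracer mass in compressible random flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moments of the tracer mass in a disc of radius $r$ are determined, up to a factor tending to one, for smooth two-dimensional compressible random flows that are homogeneous, locally isotropic and renewing. For every real order $n>0$ it is proved that $\langle m_r^n\rangle\sim A_n\,r^{\xi_n}|\ln r|^{\chi_n}$ with $0<A_n<\infty$. The exponents $\xi_n$ are those predicted by Bec, Gawędzki and Horvai. The power law is exact below the order at which they saturate, but it can fail from that order on. The exponent $\chi_n$ takes only the values $1$, $0$, $-1/2$ and $-3/2$. It equals $-3/2$ beyond the critical order whenever the correlation dimension exceeds one, as in the Kraichnan model with compressibility degree below $1/6$.

---

Tracers carried by a smooth compressible random flow, such as floaters on the surface of a turbulent liquid, gather on a moving fractal set. The clustering is measured by the moments of the mass in a small disc, which are usually taken to be powers of the radius. We ask when this is true, and what replaces the power law when it is not.

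We work on the torus $\mathbb T=\mathbb R^2/\mathbb Z^2$ and identify maps and measures with their lifts to the plane. The flow is **renewing**. This means that its maps $\phi_1,\phi_2,\dots$ over successive unit time intervals, counted backward from time zero, are independent copies of a random orientation-preserving $C^2$ diffeomorphism $\phi$. Put
$$W=D\phi(0),\qquad e^{\alpha}=|W^Te_1|,\qquad e^{\alpha+\beta}=\det W .$$
We make four assumptions.

- (H1) The law of $\phi$ is invariant under conjugation by translations, and that of $W$ under conjugation by rotations.
- (H2) The first two derivatives of $\phi$ and $\phi^{-1}$ are bounded by a random variable $N\ge1$ with finite moments of all orders.
- (H3) The pair $(\alpha,\beta)$ has a smooth density which, with all its derivatives, decays faster than any exponential.
- (H4) The top Lyapunov exponent $\mathbb E\alpha$ is positive.

Nothing is assumed about mixing or about the structure of the attractor. By homogeneity, the measures $\rho_t=(\phi_1\circ\dots\circ\phi_t)_*dx$ form a martingale, so they converge weakly, almost surely, to a measure $\rho_\infty$ [1]. The **Lagrangian moments** of mass are
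$$\langle m_r^n\rangle=\mathbb E\int_{\mathbb T}\rho_\infty(\mathcal B_r(x))^n\,\rho_\infty(dx),\tag{1}$$
where $\mathcal B_r(x)$ is the disc of radius $r$ around $x$.

Bec, Gawędzki and Horvai [2], extending ideas of [3], related the exponents of (1) to the large deviations of the stretching rates and found that they saturate. Their argument follows a small parallelogram backward in time and postulates a pure power law for its mass. The prediction was tested on surface flows in [4], and related physical theories appear in [5,6]. The rigorous results that we know of concern the information dimension [7] and the order $n=1$, which is governed by the two-point motion [8]. The purpose of this letter is to obtain the exact asymptotics of (1) at all positive orders. This proves the exponents of [2], establishes limiting amplitudes, and reveals logarithmic factors that a large-deviation argument cannot detect.

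By isotropy, the variables $(\alpha_t,\beta_t)$ attached to a product $W_1\cdots W_t$ of independent copies of $W$ form a random walk. Its **cumulant function**
$$\Lambda(p_1,p_2)=\ln\mathbb E\,e^{-p_1\alpha-p_2\beta},\qquad p_1=h+\mu,\quad p_2=h-\mu,\tag{2}$$
is analytic and strictly convex. If $e^{(s\pm y)/2}$ are the singular values of $W$, with $y\ge0$, then $\alpha+\beta=s$ and $e^{\alpha-\beta}=e^y\cos^2\vartheta+e^{-y}\sin^2\vartheta$ for an independent uniform angle $\vartheta$. Hence
$$e^{\Lambda}=\mathbb E\big[e^{-hs-\mu y}c_\mu(y)\big],\qquad c_\mu(y)=\int_0^{2\pi}(\cos^2\vartheta+e^{-2y}\sin^2\vartheta)^{-\mu}\frac{d\vartheta}{2\pi}.\tag{3}$$
The product $e^{-\mu y}c_\mu(y)$ is the Legendre function $P_{-\mu}(\cosh y)$, so $\Lambda$ is symmetric under $\mu\to1-\mu$.

Since $\mathbb E\det W=1$, we have $\mathbb E(\alpha+\beta)<0$. For $0\le\mu\le1$ let $h(\mu)$ be the largest zero of $\Lambda$ in $h$. This function is analytic, strictly concave and symmetric about $1/2$, with $h(0)=0$. By (H4), $h'(0)>1$. Thus $\Lambda(\cdot,0)$ has a unique positive zero $D$, and $h(\mu)>\mu$ exactly for $0<\mu<D/2$. Define $\xi_n$ by
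$$n=h(\mu)+\mu,\qquad \xi_n=2h(\mu),\qquad 0<\mu\le\tfrac12\min(1,D).\tag{4}$$
The **critical order** $n_{\rm cr}$ is the last value of $n$ in (4). Beyond it we set $\xi_n=\xi_\infty\equiv\xi_{n_{\rm cr}}$.

For $n<n_{\rm cr}$ one has $\max(n,2n-1)<\xi_n<2n$. If $D\le1$, then $\xi_\infty=n_{\rm cr}=D$. If $D\ge1$, then $\xi_\infty=2n_{\rm cr}-1$ and $d\xi_n/dn$ vanishes at $n_{\rm cr}$, with $n_{\rm cr}>1$ when $D>1$. Because $c_\mu$ is bounded for $\mu<1/2$, $\Lambda$ generates the large deviations of the stretching rates in that range, and (4) is the relation proposed in [2].

**Theorem.** *Under (H1)–(H4), for every real $n>0$ there is a constant $0<A_n<\infty$ such that*
$$\lim_{r\to0}\ \frac{\langle m_r^n\rangle}{r^{\xi_n}\,|\ln r|^{\chi_n}}=A_n.\tag{5}$$
*The number $D=\xi_1$ is the correlation dimension, and $\chi_n$ is given by*

| | $n<n_{\rm cr}$ | $n=n_{\rm cr}$ | $n>n_{\rm cr}$ |
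|---|---|---|---|
| $D>1$ | $0$ | $-1/2$ | $-3/2$ |
| $D=1$ | $0$ | $0$ | $-1/2$ |
| $D<1$ | $0$ | $1$ | $0$ |

As in [2], we evolve a small set backward in time, but only while the flow is truly linear on it. Two geometric estimates then replace the postulated power law. They reduce the problem for very eccentric ellipses to a renewal equation in one variable. The final step returns from ellipses to discs.

Constants implied by $\lesssim$, $\asymp$ and $O$ never depend on the scales or on $t$. The letter $\gamma$ denotes a small positive constant that may change between lines, and $\epsilon>0$ is arbitrary. A term is called negligible if it is smaller than every power of the scale. We write $q=n+1$ and $n'=\min(n,1)$.

We first introduce the **mass of an ellipse**. Fix a smooth radial nonincreasing function $K$, equal to one for $|x|\le1/2$ and to zero for $|x|\ge1$. In coordinates $(x_1,x_2)$ rotated by an angle $\theta$, set
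$$m_{a,b}=\rho*K(e^ax_1,e^bx_2),\qquad M_n(a,b)=\langle m_{a,b}^n\rangle .\tag{6}$$
From now on $\langle\cdot\rangle=\mathbb E\int\cdot\,d\rho$, where $\mathbb E$ includes the average over $\theta$. The function $M_n$ is symmetric and nonincreasing in each argument. For $z=(a,b)$ with $a\ge b$ we write $s=a+b$ and $y=a-b$.

Let $Q$ be the box $|x_1|\le e^{-a}$, $|x_2|\le e^{-b}$. By Fubini's theorem, $|Q|^{-1}\int\rho(x+Q)^qdx$ lies between $\frac14\int\rho(x+Q/2)^nd\rho$ and $\int\rho(x+2Q)^nd\rho$. By Minkowski's inequality, $\int\rho(x+Q)^qdx$ changes by a bounded factor when $Q$ is doubled. Therefore
$$M_n(a,b)\asymp e^{s}\,\mathbb E\int_{\mathbb T}\rho(x+Q)^q\,dx,\tag{7}$$
and bounded shifts of $z$ change $M_n$ by bounded factors. Jensen's inequality, periodicity and the covering of a square by $O(e^y)$ boxes give
$$e^{-ns}\lesssim M_n(a,b)\lesssim(1+e^{-b})^{2n},\qquad M_n(b,b)\lesssim e^{ny}M_n(a,b).\tag{8}$$

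The **linearized flow** defines a Markov operator $Pf(z)=\mathbb Ef(z')$, where $e^{a'}\ge e^{b'}$ are the singular values of $\mathrm{diag}(e^a,e^b)W$. Consider the cones
$$\mathcal C=\{b\ge1,\ 0\le y\le 3b/4\},\qquad \mathcal C_c=\mathcal C\cap\{y\ge cb\},$$
where $c>0$ is small. With a superscript indicating the measure $\rho_t$, $t\le\infty$, we claim that
$$M_n^{t+1}=\big(1+O(e^{-\gamma b})\big)\,PM_n^{t}\qquad\text{on }\mathcal C.\tag{9}$$

Indeed, $\rho_{t+1}$ has the law of $\phi_*\rho_t$ with $\phi$ independent of $\rho_t$. The left side of (9) thus involves the kernel evaluated at $\phi(x')-\phi(x)$. Replacing this vector by $D\phi(x)(x'-x)$ gives exactly $PM_n^t$, by (H1). Where either kernel is nonzero, $|x'-x|\le Ne^{-b}$, so the arguments of $K$ differ by $O(N^3e^{a-2b})$. This is $O(e^{-b/8})$ when $N\le e^{b/24}$. The $n$th powers of the two masses then differ by $O(e^{-n'b/8})$ times the $n$th power of the mass in the doubled linearized ellipse, whose average is $O(PM_n^t)$. The event $N>e^{b/24}$ contributes negligibly, by (H2) and (8). This proves (9).

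The same comparison of kernels shows that $\ln M_n$ is uniformly Hölder continuous on unit scales. Moreover,
$$0\le a'-a-\alpha\le N^4e^{-2y},\qquad a'+b'=s+\alpha+\beta .\tag{10}$$
It follows that
$$M_n^{t+1}(a,b)=\big(1+O(e^{-\gamma b})\big)\,\mathbb E\,M_n^t(a+\alpha,b+\beta)\qquad\text{on }\mathcal C_c.\tag{11}$$

The two geometric estimates use only the average over $\theta$. They hold for every random measure $\rho$ of mass at most one and all $a\ge b\ge0$. For $\tau,\tau'\in[0,1]$ write
$$\Delta_af=f(a+\tau,b)-f(a,b),\qquad \Delta_bf=f(a,b-\tau')-f(a,b).$$

The **lengthening estimate** is
$$0\le\Delta_bM_n(a,b)\lesssim e^{-n'y}M_n(b,b).\tag{12}$$
To see it, note that the kernel of $\Delta_bm$ is nonnegative and is bounded by a constant times
$$e^b|x|\ \mathbf 1\{|x_1|\le e^{-a},\ |x|\le e^{1-b}\}.\tag{13}$$
The angular average of (13) is $O(e^{-y})\mathbf 1\{|x|\le e^{1-b}\}$. For $n\le1$ we apply Jensen's inequality to $\Delta_b(m^n)\le(\Delta_bm)^n$, as in the theory of projections and self-affine measures [9]. For $n>1$ we use $\Delta_b(m^n)\le n\,\rho(\mathcal B_{e^{1-b}}(x))^{n-1}\Delta_bm$.

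The **thinning estimate** concerns the mass per unit width, $v=e^am_{a,b}$. Put
$$F_n=\langle v^n\rangle=e^{na}M_n,\qquad \|f\|^q=e^b\,\mathbb E\int_{\mathbb T}|f|^qdx,$$
so that $\|v\|^q\asymp F_n$. For any fixed $0<k\le n$ we claim that
$$\|\Delta_av\|^q\lesssim X(a,b)\equiv e^{na+(k-1)_+y}M_k(a,a).\tag{14}$$
This is a form of the smoothing property of the Radon transform [10], which we prove directly.

We have $\Delta_av=e^a\rho*\psi$, where $\psi=\psi_0(e^ax_1,e^bx_2)$, and $\psi_0$ is smooth, supported in the unit disc, and satisfies $\int\psi_0\,dx_1=0$. As $\rho*\psi$ is bounded, it suffices to treat $k=n$. Divide $\mathbb T$ into square cells of side $\asymp e^{-a}$ and write $\rho=\sum c_j\nu_j$, with $\nu_j$ a probability measure on the $j$th cell. Consider the linear map $(c_j)\mapsto\sum c_j\,\nu_j*\psi$ from $\ell^q$ to $L^q(e^s\,dx\,d\theta)$. Its norm is $O(1)$ for $q=1$ and $O(e^y)$ for $q=\infty$.

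For $q=2$, let $\Psi$ be the autocorrelation of $\psi_0$. Two translates of $\psi$ at distance $Le^{-a}$ have scalar product
$$\int\Psi(L\sin\theta,\,e^{-y}L\cos\theta)\,d\theta ,$$
which vanishes if $e^{-y}L>2$. Otherwise, for large $L$, substitute $u=L\sin\theta$ and note that $|\cos\theta|=1+O(L^{-2})$ on the support. The term of order $L^{-1}$ vanishes because $\int\Psi(u,\cdot)\,du=0$, and the remainder is $O(L^{-3})$. This is summable over the cells, so the norm is $O(1)$ by Schur's test. Riesz–Thorin interpolation bounds the $q$th power of the norm by $O(e^{(n-1)_+y})$. Since $\mathbb E\sum c_j^q\asymp M_n(a,a)$, we obtain (14).

Summing the increments from $a=b$ gives
$$F_n(a,b)^{1/q}\lesssim\sum_{0\le j\le y}X(b+j,b)^{1/q}.\tag{15}$$
We shall also need the Lagrangian versions of (14),
$$\langle|\Delta_av|^n\rangle\lesssim F_n^{1/q}X^{n/q},\qquad |\Delta_aF_n|\lesssim F_n^{1-n'/q}X^{n'/q}.\tag{16}$$
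The derivatives of $\psi_0$ share its cancellation. By Sobolev's inequality on a rescaled box, (14) therefore holds also for $f^*(x)=\sup_{x+Q}|\Delta_av|$. Now
$$\int|\Delta_av|^nd\rho\le|Q|^{-1}\int\rho(x+Q)\,f^*(x)^n\,dx,$$
and Hölder's inequality yields the first bound in (16). The second follows by subadditivity if $n\le1$ and by Hölder's inequality if $n>1$.

Amplitudes will come from a **renewal lemma** in the spirit of Goldie's implicit renewal theory [11]. Let $\mathcal Tf(x)$ be either $\mathbb E[e^{-n\alpha}f(x+\beta)]$ or $\mathbb Ef(x+\alpha)$. Let $\Lambda_0$ be $\Lambda(n,\cdot)$ or $\Lambda(\cdot,0)$ accordingly.

**Lemma.** *Let $f\ge0$ be locally bounded and vanish for $x<0$. Suppose that its decay rate $\bar p=\sup\{p:f=O(e^{-px})\}$ is finite and that $f-\mathcal Tf=O(e^{-(\bar p+\gamma)x})$ as $x\to\infty$. Then $\Lambda_0(\bar p)=0$. If this zero is simple, then $f=Ae^{-\bar px}(1+O(e^{-\gamma'x}))$ with $A>0$ and $\gamma'>0$.*

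For the proof let $g=f-\mathcal Tf$ and $\hat f(p)=\int e^{px}f\,dx$. The transform $\hat g$ is analytic for $\mathrm{Re}\,p<\bar p+\gamma$, and $(1-e^{\Lambda_0})\hat f=\hat g$ for $\mathrm{Re}\,p<\bar p$. By (H3), finiteness of $\hat f(p)$ implies $\mathcal Tf=O(e^{-px})$, so $\bar p$ is the abscissa of convergence of $\hat f$.

By Landau's theorem [12], the transform of a nonnegative function is singular at its abscissa. Thus $\Lambda_0(\bar p)=0$, and $\hat f$ has a true pole there. By (H3), $e^{\Lambda_0}$ decays rapidly in vertical strips and has modulus less than one elsewhere on the line $\mathrm{Re}\,p=\bar p$. We may therefore shift the inversion contour of $\widehat{\mathcal Tf}=e^{\Lambda_0}\hat g/(1-e^{\Lambda_0})$ slightly past this line, meeting no other pole. The residue is nonzero and $f\ge0$, so $A>0$. This proves the lemma.

We can now identify the **scaling exponents**. Let $\zeta(n)$ be the decay rate of $M_n(a,a)$ for $\rho_\infty$. Fix $n<n_{\rm cr}$ and $\xi>\max(n,2n-1)$, and put $p=\xi-n$. Suppose that $M_n^t(a,a)\lesssim Be^{-\xi a}$ for $a\ge0$, with $B\ge1$. Taking $k=n$ in (14) gives $X\lesssim Be^{-pb-\gamma y}$. Then (15) and (16) give
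$$F_n^t(a,b)\lesssim Be^{-pb},\qquad|\Delta_aF_n^t|\lesssim Be^{-pb-\gamma y}.\tag{17}$$
Let $U_t(b)=F_n^t(3b/2,b)\mathbf 1_{b\ge0}$. In (11), steps larger than $b/20$ contribute negligibly. For the other steps, (17) lets us move the first argument back to the ray $a=3b/2$. Hence, for $b\ge1$,
$$U_{t+1}(b)=\mathbb E\big[e^{-n\alpha}U_t(b+\beta)\big]+O\big(Be^{-(p+\gamma)b}\big).\tag{18}$$
The same $\gamma$ serves for all larger $\xi$.

First take $\xi<\xi_n$, so that $\Lambda(n,p)<0$. By (8) we may use $B=B_t\equiv1+\sup_be^{pb}U_t(b)$, and $B_0$ is finite because $p<n$. For $b$ beyond a large fixed $b_0$, (18) bounds $e^{pb}U_{t+1}$ by $(1-\gamma)B_t$. For $b\le b_0$ that quantity is bounded by a constant. So $B_t$ stays bounded, and the limit $t\to\infty$ shows that $\zeta(n)\ge\xi_n$.

Next take $t=\infty$ and let $\xi\uparrow\zeta(n)$. By (8) and (17), $U\equiv U_\infty$ has decay rate $\zeta(n)-n$, so the lemma applies to (18). It gives
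$$\zeta(n)=\xi_n,\qquad U(b)=Ae^{-(\xi_n-n)b}\big(1+O(e^{-\gamma b})\big)\qquad(n<n_{\rm cr}).\tag{19}$$
By (8), the bounds (17) now hold with $\xi=\xi_n$. From here on $\rho=\rho_\infty$.

For $n=1$ the moment is linear in the kernel, and $|Wx|$ has the law of $e^\alpha|x|$. Thus $PM_1(a,a)=\mathbb EM_1(a+\alpha,a+\alpha)$. Since $\zeta$ is nondecreasing, $\zeta(1)>0$. Then (9) and the lemma give
$$M_1(a,a)\sim Ae^{-Da},\qquad A>0.\tag{20}$$

The function $\zeta$ is also concave, by Hölder's inequality, and hence continuous. If $D\ge1$, its left derivative at $n_{\rm cr}$ vanishes. If $D<1$, then $\zeta(n_{\rm cr})=D=\zeta(1)$. In both cases it is constant beyond $n_{\rm cr}$, so $\zeta(n)=\xi_n$ for all $n>0$.

We turn to the precise behavior of **eccentric ellipses**. For a given $n$, fix from now on $p_1=\min(n,n_{\rm cr})$ and $p_2=\xi_n-p_1$, with the corresponding $h$ and $\mu$. Set
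$$\Omega=e^{-p_1a-p_2b}=e^{-hs-\mu y},\qquad R=M_n/\Omega .$$
Since $\Lambda(p_1,p_2)=0$, the weight $e^{-p_1\alpha_t-p_2\beta_t}$ defines a tilted expectation $\tilde{\mathbb E}$. Under it the walk has drift $-\omega$, where $\omega=\nabla\Lambda(p_1,p_2)$.

For $k\le n$ and $b\ge0$ we have $M_n\lesssim M_k$. Using (17) at orders $k\uparrow p_1$ we get
$$R\lesssim e^{\epsilon b}\qquad\text{on }\mathcal C.\tag{21}$$
Unless $n=D\le1$, we shall show that
$$R=A+O(e^{-\gamma b})\qquad\text{on every }\mathcal C_c,\tag{22}$$
where $A=0$ if $D>1$ and $n>n_{\rm cr}$, and $A>0$ otherwise. For $n<n_{\rm cr}$ this follows from (17) and (19). Three cases remain.

Suppose that $D>1$ and $n\ge n_{\rm cr}$. In (14) take $k=n_{\rm cr}-\eta>1$. Since $\xi_k=\xi_\infty-O(\eta^2)$,
$$X(a,b)\lesssim\exp\big[(n-n_{\rm cr})a-p_2b-\eta y+C\eta^2a\big].$$
For small $\eta$ the last two terms sum to at most $-\gamma b$ on $\mathcal C_c$. If $n>n_{\rm cr}$, choose also $\eta<n-n_{\rm cr}$. The sum in (15) is then dominated by its last term, which gives (22) with $A=0$. If $n=n_{\rm cr}$, then (16) and (21) give $|\Delta_aF_n|\lesssim e^{-(p_2+\gamma)b}$. Hence (18) holds with $p=p_2$, which is the decay rate of $U$ by (8) and (21). The lemma gives (22).

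Suppose that $D<1$ and $n>D$. Since $n'>D$, the lengthening estimate yields
$$0\le\Delta_bM_n\lesssim e^{-Da-\gamma b}\qquad\text{on }\mathcal C_c.\tag{23}$$
Let $V(a)=M_n(a,2a/3)\mathbf 1_{a\ge0}$. Its decay rate is $D$, by (21) and because $V(a)\ge M_n(a,a)$. By (11) and (23), $V(a)=\mathbb EV(a+\alpha)+O(e^{-(D+\gamma)a})$. The lemma and (23) give (22).

Suppose that $D=1$ and $n>1$. It again suffices to prove (23), but now (12) has no gain. Put $\delta=c/4$, so that $\delta a\le y/2$ on $\mathcal C_c$. Split $\rho=\rho^{\rm h}+\rho^{\rm l}$, where $\rho^{\rm h}$ is carried by the cells of side $\asymp e^{-a}$ that are heavier than $e^{-\delta a}$. By (20), $\mathbb E\rho^{\rm h}(\mathbb T)\lesssim e^{-a+\delta a}$.

Write the bound $\Delta_bM_n\le n\langle m_{a,b-1}^{n-1}\Delta_bm\rangle$ as an integral over pairs of points. By (13), pairs containing a heavy point contribute $O(e^{-y-a+\delta a})=O(e^{-a-y/2})$. By Hölder's inequality, the other pairs contribute $O(M_n^{1-1/n}(M_n^{\rm l})^{1/n})$, where $M^{\rm l}$ refers to $\rho^{\rm l}$. From (15) with $k=1$,
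$$M_n^{\rm l}(a,b)\lesssim b^q\max_{b\le a'\le a}e^{-n(a-a')}M_1^{\rm l}(a',a').$$
If $a-a'\ge\delta a/4$, the term is $O(e^{-a-\gamma b})$ by (20). Otherwise every disc of radius $e^{-a'}$ has light mass $O(e^{-\delta a/2})$, and
$$M_1^{\rm l}(a',a')\lesssim e^{-\eta\delta a/2}M_{1-\eta}(a',a')\lesssim e^{-a'-\eta\delta a/2+C\eta^2a}.$$
For small $\eta$ this gives the same bound. Together with (21), it proves (23) and completes the proof of (22).

The case $n=D=1$ is covered by (20). In the **resonant case** $n=D<1$, we replace (22) by
$$R=F_n=A\Big(\frac{\omega_2}{\omega_1}\,a-b\Big)+o(a)\qquad\text{on every }\mathcal C_c,\quad A>0.\tag{24}$$
Here $\omega_2>\omega_1>0$, because $\mu<1/2$ and $D$ is the larger zero of $\Lambda(\cdot,0)$. For $k$ near $D$ let $\kappa_k$ be the larger zero of $\Lambda(k,\cdot)$. It is analytic, vanishes at $D$ with negative slope, and equals $\xi_k-k$ for $k<D$. The main point is to show that, for $k<1$ slightly above $D$,
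$$\langle(\Delta_bv)^k\rangle\lesssim e^{-(\kappa_k-\epsilon)b}\qquad\text{on }\mathcal C_c.\tag{25}$$

Let $\Sigma$ be the double sector of radius $e^{-b}$ and half-angle $e^{-y}$ around the $x_2$ axis, with its vertex removed. Put $J(a,b)=e^{ka}\langle\rho(x+\Sigma)^k\rangle$. On splitting a sector into narrower ones, concavity and subadditivity of the $k$th power give
$$J(a',b)\lesssim J(a,b)\lesssim e^{(1-k)(a'-a)}J(a',b)\qquad(a'\ge a\ge b).\tag{26}$$
Choose $\lambda\in(1,3/2)$ with $\lambda^2<1+c$ and $\lambda(1-D)<1$, and put $j(b)=J(\lambda b,b)\mathbf 1_{b\ge0}$. By (26), $j(b)\lesssim J(b,b)\lesssim e^{(k-D+\epsilon)b}$.

Pull the sector with $a=\lambda b$ back through a fixed number $T$ of steps. To leading order, the linear part multiplies its length by $e^{-\beta_T}$ and its width by $e^{-\alpha_T}$. The nonlinear part bends it by an angle of order $e^{-b}\ll e^{-y}$. Outside a negligible event, the preimage thus lies in a sector with parameters $(a+\alpha_T-2,\,b+\beta_T-1)$. By (H1), its axis is uniform and independent of $(\alpha_T,\beta_T)$. With (26) we get, up to a negligible term,
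$$j(b)\le C\,\mathbb E\Big[\big(e^{-k\alpha_T}+e^{-\alpha_T+\lambda(1-k)\beta_T}\big)\,j(b+\beta_T-1)\Big],$$
where $C$ does not depend on $T$.

The operator on the right multiplies $e^{-pb}$ by $Ce^p\big(e^{T\Lambda(k,p)}+e^{T\Lambda(1,\,p-\lambda(1-k))}\big)$. The symmetry of $\Lambda$ gives $\Lambda(1,p)=\Lambda(1+p,0)$, which is negative for $-1<p<D-1$. Both exponents in the multiplier are therefore negative for $k$ near $D$ and $p<\kappa_k$ near zero. Take $T$ so large that the multiplier is less than one at $p=D-k-\epsilon$ and at $p=\kappa_k-\epsilon$. Iterating the inequality gives $j(b)\lesssim e^{-(\kappa_k-\epsilon)b}$.

Now decompose (13) into annuli of outer radius $e^{-b'}$, with $b'=b-1,b,b+1,\dots$. For $b'\le\lambda b$, an annulus contributes $O(e^{-k(b'-b)}J(a-2,b'))$ to the left side of (25), and $J(a-2,b')\lesssim j(b')$. These terms sum to the required bound. By Jensen's inequality in $\theta$, the remaining core contributes $O(e^{kb}M_k(\lambda b,\lambda b))$, which is bounded if $k<\lambda D$. Since $\kappa_k<0$, (25) follows.

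Let $Y$ be the sum of $|\Delta_av|$ at $(a,b)$ and $(a,b-\tau')$. Let $Z$ be the sum of $\Delta_bv$ at $(a,b)$ and $(a+\tau,b)$. Then $|\Delta_a\Delta_bv^n|\le2\min(Y,Z)^n$, so
$$|\Delta_a\Delta_bF_n|\le2\,\langle Y^{n-\eta}\rangle^{1/2}\langle Z^{n+\eta}\rangle^{1/2}.$$
At order $k=n-\eta$, (16) and (17) give $\langle Y^k\rangle\lesssim\exp[-\kappa_kb-\kappa_kyk/(k+1)]$. Here $\kappa_{n-\eta}\asymp\eta$, whereas $\kappa_{n-\eta}+\kappa_{n+\eta}=O(\eta^2)$. With (25) and small $\eta$ we conclude that $|\Delta_a\Delta_bF_n|\lesssim e^{-\gamma b}$ on $\mathcal C_c$.

Fix $\tau'>0$ and let $d_k(b)=(\Delta_bF_k)(3b/2,b)\mathbf 1_{b\ge1}$. Subtracting two instances of (11) and using the last bound gives
$$d_n(b)=\mathbb E[e^{-n\alpha}d_n(b+\beta)]+O(e^{-\gamma b}).$$
The decay rate $\bar p$ of $d_n$ is nonnegative by (21). Since $\Delta_b(v^k)\asymp(\Delta_bv)(v+\Delta_bv)^{k-1}$, we also have $d_{n-\eta}^2\lesssim d_nd_{n-2\eta}$. For $k<n$, (22) gives $d_k\asymp e^{-\kappa_kb}$ at large $b$. Hence $\bar p\le2\kappa_{n-\eta}-\kappa_{n-2\eta}$, which tends to zero with $\eta$. Thus $\bar p=0$, and by the lemma $\Delta_bF_n$ has a positive limit on $\mathcal C_c$. Being additive in $\tau'$, this limit equals $A\tau'$.

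Finally let $f(a)=F_n(a,2a/3)\mathbf 1_{a\ge0}$ and $g(a)=f(a)-\tilde{\mathbb E}f(a+\alpha)$. By (11) and the limit just found, $g(a)\to A(\omega_2-2\omega_1/3)$ as $a\to\infty$. Also $g$ decays exponentially as $a\to-\infty$. Since $f=O(e^{\epsilon a})$ and $\tilde{\mathbb E}e^{\epsilon\alpha}<1$ for small $\epsilon$, we have $f(a)=\sum_{t\ge0}\tilde{\mathbb E}g(a+\alpha_t)$. The walk has drift $-\omega_1$, so the renewal theorem gives $f(a)\sim A(\omega_2/\omega_1-2/3)a$. Adding the increments in $b$ proves (24).

It remains to **return to discs**. Suppose first that $\mu<1/2$, which means $n<n_{\rm cr}$ or $D<1$. Run the chain $P$ from $(a,a)$ for $T=\lfloor c_0a\rfloor$ steps. Let $\mathcal E$ be the event
$$\sum_{i\le T}\ln\max(\|W_i\|,\|W_i^{-1}\|)\le a/20,$$
on which the chain stays in $\mathcal C\cap\{y\le b/2\}$. For small $c_0$, Chernoff's bound, (H2) and (8) show that the complement of $\mathcal E$ contributes $o(e^{-\xi_na})$ to the iteration of (9). They also show that its tilted probability tends to zero. Using the angular average in (3), we obtain
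$$e^{\xi_na}M_n(a,a)=(1+o(1))\,\tilde{\mathbb E}\Big[\frac{R(z_T)}{c_\mu(y_T)}\,\mathbf 1_{\mathcal E}\Big]+o(1).$$

The displacement of the chain differs from $(\alpha_T,\beta_T)$ by at most $-\ln|\cos\vartheta|$ in each coordinate. Under the tilted law, $\vartheta$ has a density $O(|\cos\vartheta|^{-2\mu})$, which is integrable. Hence $z_T=(a,a)-T\omega+o(T)$ in probability. As $\omega_2>\omega_1$, this point lies in some $\mathcal C_c$.

On $\mathcal E$, $R$ is $O(a)$ in the resonant case and bounded otherwise, by (17) or by monotonicity in $b$. Moreover $1\le c_\mu(y)\uparrow c_\mu(\infty)<\infty$. By (22), $e^{\xi_na}M_n(a,a)$ thus tends to $A/c_\mu(\infty)$. In the resonant case, (24) makes it asymptotic to $A(\omega_2/\omega_1-1)a/c_\mu(\infty)$. These are the values $\chi_n=0$ and $\chi_n=1$.

Suppose now that $\mu=1/2$, which means $D\ge1$ and $n\ge n_{\rm cr}$, with $n=D=1$ excluded. Then $c_\mu(\infty)=\infty$, and the eccentricity has no drift. We use the coordinates $(s,y)$ and put $w=\partial_h\Lambda>0$. By (10),
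$$Pe^{-h's-\mu'y}\le e^{\Lambda(h'+\mu',\,h'-\mu')}\,e^{-h's-\mu'y}\qquad(\mu'\ge0).\tag{27}$$
Call a function **localized** if it is $O(\Omega\,e^{-\gamma(|s|+y)})$. Let $\mathcal C'=\{s\ge\max(3,5y)\}\subset\mathcal C$ and $f_0=A\Omega\mathbf 1_{s>0}$, with $A$ from (22). Let $f$ equal $M_n$ on $\mathcal C'$ and $f_0$ elsewhere. We claim that
$$g\equiv f-Pf=A\,\Omega\,g_0(s)+\text{a localized function},\tag{28}$$
where $g_0(s)=\mathbf 1_{s>0}-\tilde{\mathbb E}\mathbf 1_{s+\alpha+\beta>0}$. This function decays faster than any exponential and has integral $w$.

Indeed, for $y\le s/10$ a step out of $\mathcal C'$ is negligible, and (9) and (21) apply. For $y\ge s/10$, a step into $\{y\le s/20\}$ is negligible, and outside that set $f-f_0$ is localized by (22). There (10) also shows that $f_0-Pf_0-A\Omega g_0$ is $O(\Omega e^{-\gamma y})$, with additional rapid decay as $s\to-\infty$. This proves (28).

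By (21), $f\lesssim e^{-(h-\epsilon)s-y/2}$, so $P^tf\to0$ by (27). Therefore $f=\Gamma g$, where $\Gamma=\sum_{t\ge0}P^t$.

To evaluate $\Gamma$ at $y=0$, let $\nu_t(x,u)$ be the tilted density of $(\alpha_t+\beta_t,\alpha_t-\beta_t)$. Before tilting, and given the eccentricity $y$ of the product matrix, $u$ has the density $\pi^{-1}e^{u/2}[2(\cosh y-\cosh u)]^{-1/2}$ on $|u|<y$. So $\nu_t$ is even in $u$ and is an Abel transform of the law of the singular values. With $G=\sum_{t\ge1}\nu_t$, Abel inversion gives
$$\Gamma g(s,0)=g(s,0)-e^{-hs}\int_{\mathbb R}ds'\int_0^\infty du\ \partial_uG(s'-s,u)\,g^\sharp(s',u),\tag{29}$$
$$g^\sharp(s,u)=\sqrt2\,e^{hs}\int_0^u\frac{g(s,y)\,\sinh y}{\sqrt{\cosh u-\cosh y}}\,dy .$$

By (H3), $\nu_1$ is a Schwartz function. The local limit theorem then says that $t\,\nu_t(-wt+\sqrt t\,x,\sqrt t\,u)$ converges in Schwartz space to a centered Gaussian. Its covariance is diagonal by evenness. In $G(-x,u)$ the sum concentrates on the times $t=x/w+O(\sqrt x)$. Applying this to $\nu_t$ and $\partial_u^2\nu_t$, and using $\partial_u\nu_t(x,0)=0$, we find constants $C_1,C_2>0$ such that
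$$G(-x,0)\sim C_1x^{-1/2},\qquad-\partial_uG(-x,u)\sim C_2\,u\,x^{-3/2}\qquad(x\to\infty).\tag{30}$$
The same sums give the uniform bounds $G(x,0)\lesssim(1+|x|)^{-1/2}$ and $|\partial_uG(x,u)|\lesssim u(1+|x|)^{-3/2}$. The power $3/2$ is the one in the local limit theorem on $SL(2,\mathbb R)$ [13].

If $g$ is localized, then $g^\sharp=O(e^{-\gamma(|s|+u)})$, and dominated convergence gives
$$\lim_{s\to\infty}s^{3/2}e^{hs}\,\Gamma g(s,0)=C_2\iint u\,g^\sharp\,du\,ds'=\iint g(s',y)\,e^{hs'}\,\Phi(y)\,dy\,ds',\tag{31}$$
for a weight $0<\Phi(y)\lesssim(1+y)e^{y/2}$. If instead $g=\Omega g_0$, then $g^\sharp=g_0(s)(\pi+O(e^{-\gamma u}))$. Integrating in $u$ shows that $e^{hs}\Gamma g(s,0)\sim\pi C_1w\,s^{-1/2}$. By (28), we obtain $\chi_n=-1/2$ whenever $A>0$. When $A=0$, we obtain a finite limit for $s^{3/2}e^{hs}M_n$ on the line $y=0$.

We must still prove the **positivity** of this last limit. By (9), $M_n\ge(1-\delta)PM_n$ everywhere, where now $\delta=\min(1,Ce^{-\gamma s})$ on $\mathcal C'$ and $\delta=1$ elsewhere. Let $\Pi=[s_0,s_0+1]\times[0,1]$ and $\Theta=\Gamma\mathbf 1_\Pi$. Let $\Theta_\delta$ be the same sum for the killed chain $(1-\delta)P$.

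The function $M_n$ is superharmonic for the killed chain and is bounded below on $\Pi$ by (8). On $\Pi$, $\Theta$ is bounded by (27). Stopping on entry to $\Pi$ and using the resolvent identity, we get, for fixed $s_0$,
$$M_n\gtrsim\Theta_\delta=\Gamma(\mathbf 1_\Pi-\delta P\Theta_\delta)\ge\Gamma(\mathbf 1_\Pi-\delta\,\Theta).$$

By (27), $\Theta\lesssim e^{-h's-\mu'y}$ whenever the corresponding $\Lambda$ is negative. On $\mathcal C'$ use $(h',\mu')=(h-\gamma/2,\,1/2)$. Off $\mathcal C'$ use $(h-\eta/10,\,1/2+\eta)$, for which $\Lambda=-w\eta/10+O(\eta^2)$. This shows that $\delta\Theta$ is localized, so (31) applies to $\mathbf 1_\Pi-\delta\Theta$. The limit equals $e^{hs_0}$ times
$$\iint\big[\mathbf 1_{[0,1]^2}-\delta(s+s_0,y)\,\Theta^0(s,y)\big]e^{hs}\Phi(y)\,dy\,ds,$$
where $\Theta^0$ corresponds to $s_0=0$. As $s_0\to\infty$, $\delta(s+s_0,y)$ decreases to zero, so the integral becomes positive. This establishes $\chi_n=-3/2$.

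We have shown in every case that $M_n(a,a)\sim A_K\,e^{-\xi_na}a^{\chi_n}$ with $0<A_K<\infty$. Choose $K=1$ on $|x|\le e^{-\epsilon}$. For $r=e^{-a}$,
$$M_n(a,a)\le\langle m_r^n\rangle\le M_n(a-\epsilon,a-\epsilon).$$
The upper and lower limits of the ratio in (5) are therefore positive and finite, and they differ by a factor of at most $e^{\epsilon\xi_n}$. Letting $\epsilon\to0$ proves the theorem. ∎

As an illustration, take the compressible **Kraichnan model** [14] studied in [2]. The velocity is Gaussian, white in time, homogeneous, and has a smooth periodic covariance $2(D_0\delta^{ij}-d^{ij}(\ell))\,\delta(t-t')$ with
$$d^{ij}(\ell)=\tfrac{D_1}{2}\big[(3-2\wp)\,\delta^{ij}\ell^2+2(2\wp-1)\,\ell^i\ell^j\big]+o(\ell^2).$$
The law of $W$ depends only on the isotropic quadratic term, so (H1) holds. Assumption (H2) follows from the standard moment bounds for derivatives of stochastic flows [15].

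Choose the time unit so that $4D_1=1$. By Itô's formula, $\alpha+\beta$ and $\alpha-\beta$ are independent Gaussians with means $-2\wp$ and $1$ and variances $4\wp$ and $2$. Hence (H3) and (H4) hold for $0<\wp<1/2$, and
$$\Lambda=\mu(\mu-1)+2\wp\,h(h+1),\qquad D=\frac{2-4\wp}{1+2\wp},$$
$$\xi_n=\frac{2n+\sqrt{(1+2\wp)^2-8\wp n^2}}{1+2\wp}-1\qquad(n\le n_{\rm cr}).\tag{32}$$
(The arXiv version of [2] prints $n$ in place of $n^2$ under the root.) The critical order is $\frac12\sqrt{1+1/(2\wp)}$ for $\wp\le1/6$ and $D$ for $\wp\ge1/6$.

The three rows of the table correspond to $\wp<1/6$, $\wp=1/6$ and $\wp>1/6$. For $\wp=1/10$, one of the two values simulated in [2],
$$\langle m_r^n\rangle\sim A_n\,r^{\sqrt6-1}\,|\ln r|^{-3/2}\qquad\text{for all }n>\sqrt6/2 .$$
For integer $n$, this is the probability of finding $n$ given tracers within distance $r$ of another one. Already for three particles it is not a pure power. At the other simulated value, $\wp=3/10$, all integer moments are asymptotically pure powers.

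The theorem also determines how frequent **heavy clusters** are. Fix $n_0>n_{\rm cr}$, and let $\chi_\infty$ be the entry in the last column of the table. Weight the Lagrangian law of $m_r\in[0,1]$ by $m^{n_0}$ and divide it by $r^{\xi_\infty}|\ln r|^{\chi_\infty}$. By (5), all moments of this measure converge, so it converges weakly. There is thus a nonzero measure $\varrho$ on $(0,1]$ such that
$$\frac{\mathrm{Prob}(m_r\in dm)}{r^{\xi_\infty}|\ln r|^{\chi_\infty}}\longrightarrow\varrho(dm)$$
vaguely on $(0,1]$, and $A_n=\int m^n\varrho(dm)$ for all $n>n_{\rm cr}$. This makes precise the observation in [2] that saturation comes from discs holding a finite fraction of the mass.

The amplitudes $A_n$ have not been computed in closed form, and the proof does not cover anisotropic or time-correlated flows. The main open question is that of higher dimensions. When $k$ stretching rates merge, the local limit theorem on $SL(k,\mathbb R)$ suggests a factor $|\ln r|^{-(k^2-1)/2}$. Proving it would require estimates for ellipsoids stronger than the direct analogues of (12) and (14).

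---

[1] Y. Le Jan, Ann. Inst. H. Poincaré Probab. Statist. **23**, 111 (1987).

[2] J. Bec, K. Gawędzki and P. Horvai, arXiv:nlin/0310015; Phys. Rev. Lett. **92**, 224501 (2004). They note that A. Fouxon also derived the relation for the exponents.

[3] E. Balkovsky, G. Falkovich and A. Fouxon, Phys. Rev. Lett. **86**, 2790 (2001).

[4] G. Boffetta, J. Davoudi and F. De Lillo, Europhys. Lett. **74**, 62 (2006).

[5] I. Fouxon and M. Mond, arXiv:1807.01167.

[6] M. Wilkinson and J. Grant, arXiv:1405.0572.

[7] F. Ledrappier and L.-S. Young, Commun. Math. Phys. **117**, 529 (1988).

[8] P. H. Baxendale and D. W. Stroock, Probab. Theory Relat. Fields **80**, 169 (1988); P. H. Baxendale, in *Spatial Stochastic Processes* (Birkhäuser, Boston, 1991), p. 189.

[9] B. R. Hunt and V. Yu. Kaloshin, Nonlinearity **10**, 1031 (1997); K. J. Falconer, Nonlinearity **12**, 877 (1999).

[10] R. S. Strichartz, Duke Math. J. **48**, 699 (1981).

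[11] C. M. Goldie, Ann. Appl. Probab. **1**, 126 (1991).

[12] D. V. Widder, *The Laplace Transform* (Princeton University Press, 1941), Chap. II.

[13] P. Bougerol, Ann. Sci. École Norm. Sup. **14**, 403 (1981).

[14] R. H. Kraichnan, Phys. Fluids **11**, 945 (1968); G. Falkovich, K. Gawędzki and M. Vergassola, Rev. Mod. Phys. **73**, 913 (2001).

[15] H. Kunita, *Stochastic Flows and Stochastic Differential Equations* (Cambridge University Press, 1990), Chap. 4.
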